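\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\pr}{\noindent{\bf Proof}. }
\newcommand{\rems}{\noindent{\bf Remarks}. }
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\sq}{\square}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Ultraviolet stability for QED in $d=3$ in every volume\\ and down to the threshold of super-renormalizability}
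\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wilson fermions on a three dimensional toroidal lattice are coupled to an abelian gauge field with propagator $|p|^{-2s}$. Ordinary QED is the case $s=1$, and the model stays super-renormalizable as long as $s>\frac12$. For every $\frac12<s\le1$ we prove upper and lower bounds on the renormalized partition function which are uniform in the lattice spacing and extensive in the volume. They hold for every charge, and for massless as well as massive fermions.
\end{abstract}

\section{Introduction}

Dimock \cite{Dim18,Dim22,Dim22b} proved ultraviolet stability for quantum electrodynamics in $d=3$, using the renormalization group of Balaban \cite{Bal}. His theorem concerns the unit torus, a massive fermion and a small charge. He remarks that any fixed volume, and probably any charge, should be accessible by the same method, whereas large volumes are a separate difficulty. In this paper we remove all three restrictions. We also allow the photon propagator to have any power singularity between that of QED and the just renormalizable one. The proof is independent of those papers.

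The model lives on the torus $(\ep\Z/\ell\Z)^3$. It has $N_f\ge1$ flavors of four component Wilson fermions with charge $e>0$ and mass $\bar m$. The photon action is
\[
\tfrac12\langle d\mathcal A,(-\Delta)^{s-1}d\mathcal A\rangle,\qquad \tfrac12<s\le1 .
\]
The model of \cite{Dim22} is $s=N_f=\ell=1$. For $s<1$ this is the reduced or nonlocal QED of the physics literature \cite{Teb,HJJY}, with a photon that propagates as if in $5-2s$ dimensions. Vacuum diagrams of order $e^{2j}$ have degree of divergence $3-j(2s-1)$, so the number of divergent orders grows without bound as $s\downarrow\frac12$.

We work on the unit lattice $\mathbb T=(\Z/n\Z)^3$ with $n=\ell/\ep$, where the parameters are $e_0=\ep^{s-1/2}e$ and $\bar m_0=\ep\bar m$. For a bond field $A$ let $T_j\psi(x)=e^{iA_j(x)}\psi(x+\hat\jmath)$ and
\[
\mathfrak D_A=\sum_{j=1}^3\Big(\gamma_j\frac{T_j-T_j^{-1}}2+1-\frac{T_j+T_j^{-1}}2\Big).
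\]
Boundary conditions are given by a constant field $\vt=\varphi/n$ with $\varphi\in[-\pi,\pi]^3$. The periodic case is $\varphi=0$ and the antiperiodic case is $\varphi=(\pi,\pi,\pi)$. Let $\om=\sqrt{-\Delta}$ act componentwise on bond fields, and set $\om^{-s}=0$ on constants. Integrating out the fermions and dividing by the free photon integral gives
\be\label{Z}
Z_n(e_0,m)=\int\det\big(\mathfrak D_{e_0\om^{-s}\xi+\vt}+m\big)^{N_f}\,d\gamma(\xi),
\ee
where $\gamma$ is the standard Gaussian measure on $\R^{3n^3}$. This is the Feynman gauge. By gauge invariance, any linear gauge fixing of the fields with mean zero gives the same value. With counterterms $m_0,\varepsilon_0$ the relative partition function is
\be\label{rel}
\frac{\mathsf Z(\ep,\ell,e)}{\mathsf Z(\ep,\ell,0)}=\exp(\varepsilon_0n^3)\,\frac{Z_n(e_0,\bar m_0+m_0)}{Z_n(0,\bar m_0)} .
\ee
We want counterterms independent of $\ell$ for which the logarithm of (\ref{rel}) is $\mathcal O(\ell^3)$ uniformly in $\ep$.

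The proof has three parts. First, minus the logarithm of the determinant is written as a sum of nonnegative, gauge invariant, finite range terms. Terms with a large local density of states can then be discarded in an upper bound, and what remains has a small Hessian. Second, the truncated model is solved approximately by a finite range recursion, which produces the vacuum energy. Third, we show that the discarded terms are rare, and control the small eigenvalues of the Dirac operator by continuing to a complex gauge field in which it has a gap.

Several ideas come from other work. Finite range decomposition by Chebyshev polynomials is due to Bauerschmidt \cite{Bau}. The formula of Bou\'e and Dupuis \cite{BD} was brought into field theory by Barashkov and Gubinelli \cite{BG1}, and our recursion iterates the equation for its minimizer studied in \cite{BG2,GM}. The use of a Poincar\'e inequality in place of diagrams follows the spirit of \cite{LOTT}, and the induction on the spectral scale resembles the one used for random matrices \cite{ESY}. Lower bounds by complexification go back to Herman \cite{Her}. Related recent results are \cite{FMR,BCCKM} on abelian gauge theories in $d=2$ and \cite{FMM} on subcritical Anderson operators.

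\section{Statement of results}

\subsection{general structure}

Constants $C,c>0$ depend only on $s$ and $N_f$ unless another dependence is shown. Distances on $\mathbb T$ are taken in the sup norm and $\sq(x,t)=\{y:|y-x|\le t\}$. The spin trace is $\tr$ and the full trace is $\Tr$. Scale $k$ refers to the length $r=2^k$, and we use it only when $n\ge2000r$. The running coupling and the volume at this scale are
\[
e_k=2^{k(s-\frac12)}e_0,\qquad \cV_k=(n/2^k)^3 .
\]

\begin{itemize}
\item Let $\beta$ be a fourth Dirac matrix, $\alpha_j=i\beta\gamma_j$ and $\Gamma=\alpha_1\alpha_2\alpha_3\beta$. The five Hermitian matrices $\alpha_j,\beta,\Gamma$ anticommute and have square one. We put
\[
H=H_A=\beta(\mathfrak D_A+m),
\]
and write $H^\mu_A$ when the mass is $\mu$. For real $A$ and $|m|\le\frac32$ this is a Hermitian nearest neighbor operator with $\|H\|\le8$ and $\Gamma H\Gamma=-H$. In a basis with $\gamma_j=\sigma_j\oplus(-\sigma_j)$ the operator $\mathfrak D_A+m$ has the form $X\oplus X^*$, so its determinant equals $|\det H|$. The symbol of $H^\mu_0$ is
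\be\label{symbol}
h^\mu(v)=\beta\mu+\sum_j\big(\alpha_j\sin v_j+\beta(1-\cos v_j)\big).
\ee
It satisfies $h^\mu(v)^2\ge c(|v|^2+\mu^2)$ for $v\in[-\pi,\pi]^3$ and $|\mu|\le\frac32$.

\item With $\la=20\sin t$ define
\[
P_k(\la)=\Big(\frac{\sin2^kt}{2^k\sin t}\Big)^{40}=\prod_{j=0}^{k-1}\cos^{40}(2^jt).
\]
This is the square of an even polynomial. It has degree less than $40r$ and $P_k(0)=1$. On $[-20,20]$ we have $1=P_0\ge P_1\ge\dots\ge0$. The two formulas also give:
\begin{enumerate}
\item[(P1)] $|P_k(\la)|\le C(1+r|\la|)^{-40}$ on $[-20,20]$ and on $\{|\mathrm{Re}\,\la|\le17,\ |\mathrm{Im}\,\la|\le1/r\}$.
\item[(P2)] $P_k\ge c$ on $[-1/r,1/r]$. If $k\ge1$ then $1-P_k(\la)\ge c\min(1,r^2\la^2)$ on $[-20,20]$.
\item[(P3)] $P_k\ge1$ on the imaginary axis, and $P_{k+1}(i/r)\ge1+c$.
\end{enumerate}

\item Let $g_k(\la)=\int_{|\la|}^{20}P_k(t)\,dt/t$ and $w_k=g_{k-1}-g_k$. Then $w_k$ is an even polynomial of degree less than $40r$, nonnegative on $[-20,20]$. Integrating $w_k'=(P_k-P_{k-1})/\la$ shows that it also obeys (P1). Furthermore
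\be\label{gbound}
0\le g_k(\la)\le C\log\big(1+(r\la)^{-4}\big).
\ee
Since $g_0=\log(20/|\la|)$, we have for every $K$
\be\label{det}
20^{-4n^3}\det(\mathfrak D_A+m)=\exp\Big(-\sum_{k=1}^K\Tr w_k(H)-\Tr g_K(H)\Big).
\ee
We write $\hat Z_n=20^{-4N_fn^3}Z_n$.

\item Because $s>\frac12$ we can fix $p,q,\ka>0$ with
\be\label{exponents}
3<q<\frac6{3-2s},\qquad \ka+\frac4p+\frac3q<1 .
\ee
These imply $p>4$ and $\ka<2s-1$. The local density of states is measured by
\begin{align*}
\tau_k(x)&=1+\sum_{j=0}^k2^{-\ka(k-j)}\,8^j\tr P_j(H)(x,x),\\
N_k(x)&=\sum_{j=0}^k2^{j-k}\,8^{-k}\sum_{y\in\sq(x,\,80\cdot2^k-40\cdot2^j)}\tau_j(y)^p .
\end{align*}
Monotonicity of the $P_j$ gives, for $j\le k$,
\be\label{mono}
\tau_j\le2^{\ka(k-j)}\tau_k,\qquad \tau_k\le C8^{k-j}\tau_j .
\ee

\item Let $\La$ be the constant of lemma \ref{local} and $\La_*=27(\La+1)$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ below $\La_*+1$ and to $0$ above $\La_*+2$. Let $\bar w_k(x)$ be the average of $8^k\tr w_k(H)(y,y)$ over $y\in\sq(x,r)$. The truncated action at scale $k$ is
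\be\label{U}
U_k(A)=N_f8^{-k}\sum_x\chi(N_k(x))\,\bar w_k(x)\ \le\ N_f\Tr w_k(H_A).
\ee
The functions $\tau_k(x),N_k(x),\bar w_k(x)$ are gauge invariant, depend on $A$ only in $\sq(x,80r)$, and have the same form for all $n$. In such a cube a constant field is a pure gauge, so they are unchanged when a constant is added to $A$.

\item Write $\la^{-s}=c_s\int_0^\infty t^{1-s}(\la^2+t^2)^{-1}dt$ and define
\[
G_k(\la)=c_s\int_0^\infty\frac{t^{1-s}}{\la^2+t^2}\Big(1-\frac{P_k(\la)}{P_k(it)}\Big)dt .
\]
This is a polynomial in $\la^2$ of degree less than $20r$. Hence $G_k=G_k(\om)$ is a convolution of range at most $20r$. By (P3) the operator $\theta_k=\om^sG_k$ satisfies
\be\label{theta}
1-P_k(\om)\le\theta_k\le1 .
\ee
The fields $G_k\xi$ and $\om^{-s}\theta_k\xi$ differ by a constant. By (P1), $\Tr P_k(\om)\le C\cV_k$.
\end{itemize}

\subsection{the flow}

Define
\[
W_k(\xi)=\sum_{j=1}^kU_j(e_0\om^{-s}\xi),\qquad V_k(\xi)=W_k(\theta_k\xi)=\sum_{j=1}^kU_j(e_0G_k\xi).
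\]
Let $(B_t)_{0\le t\le1}$ be a standard Brownian motion in $\R^{3n^3}$ with filtration $\mathcal F_t$. Starting from $u^0=0$ and $\xi^0=B_1$, the flow is
\be\label{flow}
\begin{split}
u^k_t&=-\E\big[\nabla V_k(\xi^{k-1})\,\big|\,\mathcal F_t\big],\\
\xi^k&=B_1+\int_0^1u^k_t\,dt,\\
\cE_k&=n^{-3}\,\E\Big[V_k(\xi^k)+\frac12\int_0^1\|u^k_t\|^2dt\Big].
\end{split}
\ee

\begin{prop}\label{prop}
There are $\eta\in(0,\frac12)$ and $K_0$, depending only on $s,N_f$, with the following property. Let $K\ge K_0$, $0<e_K\le\eta$, $|m|\le1$ and $n\ge2000\cdot2^K$. Then $\cE_K=\cE_K(e_0,m)$ is independent of $n$ and $\varphi$, and
\be\label{main}
-C|\log e_K|\,\cV_K\le\log\hat Z_n(e_0,m)+\cE_Kn^3\le C\cV_K .
\ee
If $\varphi\ne0$ and $n\le4000\cdot2^K$, the left side can be replaced by $-C(\varphi)$.
\end{prop}

\subsection{the theorems}

The first theorem holds for all bare masses of size up to the cutoff, so it requires no tuning and no fermion gap.

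\begin{thm}\label{thm1}
Let $\frac12<s\le1$. For $0<e_0\le c$ and $|m|\le1$ there is a number $\cE(e_0,m)$ such that for all $n\ge C$ and all $\varphi$
\[
-C\Big(1+g^{\frac6{2s-1}}+\log_+\frac1g\Big)\le\log Z_n(e_0,m)+\cE(e_0,m)\,n^3\le C\Big(1+g^{\frac6{2s-1}}\Big).
\]
Here $g=e_0n^{s-1/2}=e\,\ell^{s-1/2}$ does not depend on the lattice spacing. If $\varphi\neq0$, the logarithm on the left can be replaced by a constant $C(\varphi)$.
\end{thm}

For $s=1$ the power of $g$ is $e^6\ell^3$, as dimensional analysis suggests. The logarithm cannot be omitted for $\varphi=0$, since then $Z_n(0,0)=0$.

\begin{thm}[stability bound]\label{thm2}
Let $\frac12<s\le1$, $\bar m\in\R$ and $(\bar m,\varphi)\ne(0,0)$. For every $e>0$ and $\ep\le c(\bar m)\min(1,e^{-2/(2s-1)})$ there are counterterms $m_0,\varepsilon_0$, independent of $\ell$ and $\varphi$, with the following properties.
\begin{enumerate}
\item For all $\ell\ge1$,
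\[
\exp(-\mathsf c\,\ell^3)\le\frac{\mathsf Z(\ep,\ell,e)}{\mathsf Z(\ep,\ell,0)}\le\exp(\mathsf c\,\ell^3),
\]
where $\mathsf c=C(\bar m,\varphi)\big(1+e^{6/(2s-1)}+\log_+(1/e)\big)$.
\item As $e\to0$ the ratio tends to $1$, uniformly in $\ep$ and in $\ell$ from any bounded subset of $[1,\infty)$.
\end{enumerate}
\end{thm}

The excluded case is the one where the denominator vanishes. For $s=N_f=\ell=1$, part 2 gives the bounds $\frac12$ and $\frac32$ of \cite[Theorem 2]{Dim22}; the finitely many coarser lattices allowed there are covered by continuity in $e$.

\section{proof of theorem 1}

We first prove proposition \ref{prop}. The standard probabilistic results we use are stated in appendix \ref{A}.

\subsection{kernel bounds}

Let $A$ be real and $r=2^k$. Let $\mathcal C$ be the boundary of the rectangle $|\mathrm{Re}\,z|\le9$, $|\mathrm{Im}\,z|\le1/r$. Put
\[
\mathcal R(z)=\big(ir(H-z)\big)^{-1},\qquad R=R_k(A)=\mathcal R(i/r)=(1+irH_A)^{-1},\qquad S=R^*R .
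\]
Given sites $x,y$ we write $d=(1+|x-y|)/r$.

\begin{lem}\label{kernel}
Let $X=\mathcal R(z_1)\cdots\mathcal R(z_l)$ with $1\le l\le8$, where $z_1=z\in\mathcal C$ and the other $z_i$ are $\pm i/r$. Then
\[
|X(x,y)|\le C(1+r|z|)^5\,r^{-3}\min(d,1)^{-(3+\ka-l)_+}\sqrt{\tau_k(x)\tau_k(y)} .
\]
For $X=R$ and $X=S$ the bound holds with an additional factor $\exp(-cd)$.
\end{lem}

\pr By (P2), $\sum_{j\le k}2^{-(3+\ka)(k-j)}P_j(\la)\ge c(1+r|\la|)^{-3-\ka}$ on $[-8,8]$. So if $|f(\la)|\le(1+r|\la|)^{-3-\ka}$ on this interval, the Schwarz inequality gives
\be\label{schwarz}
|f(H)(x,y)|\le Cr^{-3}\sqrt{\tau_k(x)\tau_k(y)} .
\ee
We have $X=f(H)$ with $|f(\la)|\le C(1+r|z|)(1+r|\la|)^{-l}$. Let $j\in[0,k]$ be the largest integer with $320\cdot2^j\le|x-y|$, or $j=0$ if there is none. Thus $2^j\ge cr\min(d,1)$. Define $\pi$ by
\[
1-\pi(\la)=\prod_{i=1}^l\big(1-P_j(\la-z_i)\big).
\]
Then $f(1-\pi)$ is either zero or a polynomial of degree less than $|x-y|$, so $X(x,y)=(f\pi)(H)(x,y)$. By (P1), $|\pi(\la)|\le C(1+r|z|)^4(1+2^j|\la|)^{-4}$. Since $1+2^j|\la|\ge2^{j-k}(1+r|\la|)$, the first claim follows from (\ref{schwarz}).

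For the second claim suppose $M=\lfloor|x-y|/80r\rfloor\ge1$ and replace $\pi$ by
\be\label{piM}
\pi_M(\la)=\big(P_{k+1}(\la)/P_{k+1}(i/r)\big)^M .
\ee
This equals $1$ at $\pm i/r$ and has degree less than $80Mr$. By (P3) it is bounded on $[-8,8]$ by $\exp(-cM)P_{k+1}$, and (\ref{schwarz}) applies again.

\subsection{variation of the gauge field}

For a real bond field $a$ define, with the infimum over constant fields $v$,
\[
\|a\|_{k,x}=r^{1-3/q}\inf_v\|a-v\|_{\ell^q(\sq(x,80r))} .
\]
We write $\partial_a$ for the derivative with respect to $A$ in the direction $a$.

\begin{lem}\label{deriv}
Let $N=N_k(x)$. Let $F$ be either $N$ or one of the $\tau_j(y)$ occurring in its definition. Then for every real $A$
\[
|\partial_aF|\le CFN^{1/p}\|a\|_{k,x},\qquad|\partial_a\partial_bF|\le CFN^{2/p}\|a\|_{k,x}\|b\|_{k,x}.
\]
Moreover $\bar w_k(x)\le CN^{1/p}$, and the derivatives of $\bar w_k(x)$ obey the same bounds with $N^{1/p}$ in place of $F$ on the right.
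\end{lem}

\pr After subtracting constants and normalizing, we may assume that $a,b$ are supported in $\sq(x,80r)$ and have $\ell^q$ norm $r^{3/q-1}$. For $i\le k$ let $f$ be $P_i$ or $w_i$, and put
\[
f_y=8^i\tr f(H)(y,y),\qquad \delta_i(y)=2^{-(1-3/q)(k-i)}\Big(8^{-i}\sum_{y'\in\sq(y,20\cdot2^i)}\tau_i(y')^p\Big)^{1/p}.
\]
We claim that
\be\label{claim}
|f_y|\le C\tau_i(y),\qquad|\partial_af_y|\le C\tau_i(y)\delta_i(y),\qquad|\partial_a\partial_bf_y|\le C\tau_i(y)\delta_i(y)^2 .
\ee
The first bound is (\ref{schwarz}). For the others we may restrict $a,b$ to the bonds in $\sq(y,20\cdot2^i)$, since $f_y$ depends on no others. With $\rho=2^i$, and with $R,\mathcal R,\mathcal C,d$ taken at this length, Cauchy's formula reads
\[
f(H)=-\frac\rho{2\pi}\oint_{\mathcal C}f(z)\,(1+\sqrt{-1}\,\rho z)^7\,R^7\,\mathcal R(z)\,dz .
\]
Differentiating a resolvent doubles it and inserts a nearest neighbor vertex bounded by $C\rho|a|$ or $C\rho|b|$.

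A term with two vertices is a loop through $y$ made of three products of resolvents, with ten factors in all. One of the products has at least four factors, so its bound in lemma \ref{kernel} has no singularity. The other two have singularities no worse than $\min(d,1)^{-2-\ka}$, and they form a tree rooted at $y$. The factors $\sqrt{\tau_i}$ combine to give $\tau_i$ at $y$ and at each vertex. We sum over the vertices starting from the leaves. Since $\ka+3/p+3/q<1$, H\"older's inequality bounds each such sum by
\[
\sup_{y'}\ \rho^{-3}\sum_{y''\in\sq(y,20\rho)}\min\big(d(y',y''),1\big)^{-2-\ka}\,\tau_i(y'')\,\rho\,|a|(y'')\le C\delta_i(y),
\]
where $|a|(y'')$ is the maximum over the bonds at $y''$.

Terms with one vertex are treated in the same way. For the vertex $\partial_a\partial_bH$ we also use $\|b\|_\infty\le r^{3/q-1}\le\delta_i(y)$. Altogether we lose at most $(1+\rho|z|)^{22}$, so the contour integral is bounded by (P1). This proves (\ref{claim}), and the case $i=k$ gives the statements about $\bar w_k$.

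Now let $1\le j\le k$ and $y\in\sq(x,80\cdot2^k-40\cdot2^j)$; note that $\tau_0$ is constant. For $i\le j$ the cube $\sq(y,20\cdot2^i)$ lies inside the cube over which $\tau_{j-1}^p$ is summed in $N$. By (\ref{mono}), $\tau_i\le C2^{\ka(j-i)}\tau_{j-1}$. Therefore
\[
\delta_i(y)\le C2^{-(1-\ka-4/p-3/q)(k-i)}N^{1/p},
\]
which is summable over $i$ by (\ref{exponents}). As $2^{-\ka(j-i)}\tau_i\le\tau_j$, summing (\ref{claim}) gives the bounds for $\tau_j(y)$. Those for $N$ follow by the chain rule.
\bigskip

We note one consequence for later use:
\be\label{Nlip}
|\partial_aN_k(x)^{-1/p}|\le C2^k\|a\|_\infty .
\ee

\begin{lem}\label{photon}
The kernels of $G_k$ and $G_k^2$ are bounded by $C(1+|x|)^{s-3}$ and $C(1+|x|)^{2s-3}$ respectively. For every $\xi$,
\[
\max_x\|e_0\om^{-s}\xi\|_{k,x}^2+8^{-k}\sum_x\|e_0\om^{-s}\xi\|_{k,x}^2\le Ce_k^2\|\xi\|^2 .
\]
\end{lem}

\pr We have $G_0=0$. By (\ref{theta}) the symbol of $G_j-G_{j-1}$ is at most $\om^{-s}P_{j-1}(\om)$ in modulus. So its kernel is at most $C2^{j(s-3)}$, and it has range $20\cdot2^j$. Summing over $j$ gives the bound on $G_k$, and a convolution gives the bound on $G_k^2$.

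Up to a constant, $\om^{-s}\xi=G_k\xi+a$ with $a=\om^{-s}(1-\theta_k)\xi$. Let $1/t=1/2+1/q$. Since $q<6/(3-2s)$, the kernel of $G_k$ has $\ell^t$ norm at most $Cr^{s-3/2+3/q}$. By Young's inequality
\[
\|G_k\xi\|_{k,x}\le Cr^{s-1/2}\|\xi\|_{\ell^2(\sq(x,100r))} .
\]
By (\ref{theta}) the lattice gradient of $a$ has the form $P_k^{1/2}(\om)\xi'$, where
\[
\|\xi'\|\le C\|\om^{1-s}P_k^{1/2}(\om)\|\,\|\xi\|\le Cr^{s-1}\|\xi\| .
\]
The kernel of $P_k^{1/2}(\om)$ has range $10r$ and $\ell^2$ norm at most $Cr^{-3/2}$. Hence $\|a\|_{k,x}\le Cr^{1/2}\|\xi'\|_{\ell^2(\sq(x,100r))}$. Squaring and summing completes the proof.

\subsection{the Dirac operator in a random field}

Call a random bond field $\xi=\xi(B)$ \emph{admissible} if it has mean zero, its law is invariant under translations and coordinate reflections, and
\[
\|\xi(B)-\xi(B')\|\le2\sup_t\|B_t-B_t'\| .
\]
In the Hilbert space of square integrable random spinor fields, let $\Pi$ be the orthogonal projection onto the four dimensional space of nonrandom constant fields. If $X$ is a translation covariant random operator and $\phi$ is constant, then $\Pi X\phi=\E X\phi$. For $v\in\R^3$ we put
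\[
R_k^\mu(v)=(1+i2^kH_v^\mu)^{-1},\qquad\rho_k^\mu(v)=(1+i2^kh^\mu(v))^{-1}.
\]
The matrix $\rho_k^\mu(v)$ is the restriction of $R_k^\mu(v)$ to constant fields.

The next lemma says that the rough field acts on the fermion, to leading order, by shifting its mass. It does not involve the cutoff function $\chi$.

\begin{lem}\label{local}
There is a constant $\La$ depending only on $s$ such that the following holds for $e_K$ sufficiently small. Let $\xi$ be admissible, $A=e_0G_K\xi$ and $|m|\le1$.
\begin{enumerate}
\item For $k\le K$ we have $\E N_k(x)\le\La$ and $\PP(N_k(x)>\La+1)\le\exp(-c/e_k^2)$.
\item There is a real number $\mu$ with
\be\label{mass}
|\mu-m|\le Ce_0,\qquad\big\|\big(R_k(A+v)-\rho_k^\mu(v)\big)\Pi\big\|\le Ce_k\quad(k\le K,\ v\in\R^3).
\ee
\item For every $v$ and every box $\sq$ with sides at most $2^{K+1}$,
\[
\E\big\|1_\sq\big(R_K(A+v)^2-R_K^\mu(v)^2\big)\big\|^2\le Ce_K^2 .
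\]
\end{enumerate}
\end{lem}

\pr We take $\La\ge N_0(x)=81^35^p$. Let $k\le K$ and assume that $\E N_j(x)\le\La$ for $j<k$. In this proof $C',c'$ and $\mathcal O(\cdot)$ may depend on $\La$, while $C$ does not. The coupling $e_K$ is small depending on $\La$.
\medskip

\noindent\textbf{A.} \emph{Moments.} Lemmas \ref{deriv} and \ref{photon} give, for $F$ as in lemma \ref{deriv} at scale $j$,
\be\label{grad}
\|\nabla_\xi F\|\le Ce_jFN_j(x)^{1/p}.
\ee
Thus $\min(N_j(x),\La+2)$ has Lipschitz constant $C'e_j$, and (\ref{gauss}) gives
\be\label{tail}
\PP(N_j(x)>\La+1)\le\exp(-c'/e_j^2)\qquad(j<k).
\ee
Let $j<i\le k$. Cover $\sq(0,80\cdot2^i)$ by $C8^{i-j}$ cubes $\sq(x,2^j)$. By (\ref{mono}), $N_i(0)$ is at most $C8^{p(i-j)}$ times the maximum of $N_j$ over their centers. Hence
\[
\PP\big(N_i(0)>C8^{p(i-j)}(\La+1)\big)\le C8^{i-j}\exp\big(-c'2^{(2s-1)(i-j)}\big),
\]
and for $j=0$ this probability is zero. It follows that
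\be\label{moments}
\E\tau_i(x)^p\le\E N_i(x)^2\le C'\qquad(i\le k).
\ee

\noindent\textbf{B.} \emph{Variances.} We show that for $j\le k$ and $R=R_j(A+v)$,
\be\label{var}
\|(1-\Pi)R\Pi\|\le C'e_j,\qquad\E\|R^2-\E R^2\|_{HS}^2\le C'e_j^2\cV_j .
\ee
Let $r=2^j$, let $\phi$ be a constant field of modulus one, and let $\dot H_b=\partial H/\partial A(b)$. The Poincar\'e inequality in (\ref{gauss}) gives
\begin{align*}
\E\|R\phi-\E R\phi\|^2&\le Cr^2e_0^2\sum_{b,b'}|G_K^2(b,b')|\ \E|\langle\dot H_bR\phi,S\dot H_{b'}R\phi\rangle|,\\
\E\|R^2-\E R^2\|^2_{HS}&\le Cr^2e_0^2\sum_{b,b'}|G_K^2(b,b')|\ \E|\Tr(S^2\dot H_bS\dot H_{b'})| .
\end{align*}
By lemma \ref{kernel} and (\ref{moments}), the $L^4(\PP)$ norms of $(R\phi)(x)$, $S^2(x,y)$ and $S(x,y)$ are respectively at most
\[
C',\qquad C'r^{-3},\qquad C'r^{-3}\min(d,1)^{-1-\ka}\exp(-cd).
\]
Since $\ka<2s-1$,
\[
r^2e_0^2\sum_y(1+|x-y|)^{2s-3}\,r^{-3}\min(d,1)^{-1-\ka}\exp(-cd)\le Ce_0^2r^{2s-1}=Ce_j^2 .
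\]
This proves (\ref{var}). The first bound there also holds for $R^*=\Gamma R\Gamma$.
\medskip

\noindent\textbf{C.} \emph{The effective mass.} Consider the $4\times4$ matrices $\bar R_j(v)=\Pi R_j(A+v)\Pi$. The resolvent identity $R_j=(2-R_j)R_{j+1}$ gives, for $j<k$,
\be\label{rec}
\bar R_{j+1}=(2-\bar R_j)^{-1}(\bar R_j+\Sigma_j),\qquad\Sigma_j=\Pi R_j(1-\Pi)R_{j+1}\Pi .
\ee
By (\ref{var}), $\|\Sigma_j\|\le C'e_j^2$ for all $v$. The first and second $v$ derivatives of $R_j$ are bounded by $C2^j$ and $C4^j$. Interpolating between $\Sigma_j$ and its second derivative gives $\|\partial_v\Sigma_j\|\le C'e_j2^j$.

Where $\bar R_j$ is invertible put $Y_j=\bar R_j^{-1}-1$. By (\ref{rec}),
\[
Y_{j+1}-2Y_j=-(\bar R_j+\Sigma_j)^{-1}\Sigma_j\bar R_j^{-1}(2-\bar R_j).
\]
So wherever $\|Y_j\|$ is bounded by a fixed constant, $Y_{j+1}$ exists and
\be\label{Y}
\|Y_{j+1}-2Y_j\|+2^{-j}\|\partial_v(Y_{j+1}-2Y_j)\|\le C'e_j .
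\ee
At such points the identity $R+R^*=2R^*R$ and (\ref{var}) also give
\be\label{ward}
\|Y_j+Y_j^*\|\le C'e_j^2 .
\ee
Lemma \ref{photon} and (\ref{gauss}) give $\E|A(x)|^2\le Ce_0^2$. Hence, by the resolvent identity, $Y_0-ih^m$ and its gradient are $\mathcal O(e_0)$ for all $v$.

Take first $v=0$. Reflecting the coordinate $x_l$ conjugates $H$ by $\alpha_l\Gamma$, so $\bar R_j(0)$ commutes with these three matrices. Their commutant is spanned by $1$ and $\beta$. Also $\Gamma\bar R_j\Gamma=\bar R_j^*$. Therefore
\[
Y_j(0)=y_j+i2^j\mu_j\beta\qquad\text{with } y_j,\mu_j\text{ real}.
\]
Fix $L\ge6$ such that $\|\rho_j^\mu(v)\|\le\frac14$ whenever $v\in[-\pi,\pi]^3$, $|\mu|\le\frac32$ and $2^j\max(|v|,|\mu|)\ge L$. Let $J$ be the first $j\le k$ with $2^j|\mu_j|\ge L$, or $J=k$ if there is none. Induction with (\ref{Y}) and (\ref{ward}) shows that for $j\le J$ the matrix $Y_j(0)$ exists, $2^j|\mu_j|\le2L+1$ and $|y_j|\le C'e_j^2$. Set $\mu=\mu_J$. The numbers $e_j2^{-j}$ decrease geometrically, so (\ref{Y}) gives $|\mu-\mu_j|\le C'e_j2^{-j}$. In particular $|\mu-m|\le C'e_0$.

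Next we claim that
\be\label{Yh}
\|Y_j(v)-i2^jh^\mu(v)\|\le C'e_j\qquad(j\le J,\ 2^j|v|\le2L).
\ee
We have just seen this at $v=0$. If it holds at all earlier scales, the earlier $Y_l$ are bounded on the present ball by a constant independent of $\La$. Summing (\ref{Y}) then gives
\[
2^{-j}\partial_vY_j=i\partial_vh^\mu+\mathcal O\Big(\sum_{l\le j}e_l\Big)=i\partial_vh^\mu+\mathcal O(e_j),
\]
and integrating from $0$ to $v$ gives (\ref{Yh}).

Now fix $v\in[-\pi,\pi]^3$ and let $J'\le J$ be the largest index with $2^{J'}|v|\le2L$. By (\ref{Yh}),
\be\label{Rrho}
\|\bar R_j(v)-\rho_j^\mu(v)\|\le C'e_j
\ee
for $j\le J'$. If $J'<k$ then $\|\rho_j^\mu(v)\|\le\frac14$ for all $j\ge J'$. The map $X\mapsto(2-X)^{-1}X$ sends $\rho_j^\mu$ to $\rho_{j+1}^\mu$ and has Lipschitz constant $\frac89$ on the ball $\|X\|\le\frac12$. By (\ref{rec}) each further step thus adds at most $C'e_j^2$ to the error, and (\ref{Rrho}) holds for all $j\le k$. With (\ref{var}) and periodicity in $v$, this proves (\ref{mass}) up to scale $k$.
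\medskip

\noindent\textbf{D.} \emph{Closing the induction.} Let $j\le k$. The operator $\E R_j(A+v)^2$ is a Fourier multiplier. Its symbol at $v'\in\frac{2\pi}n\Z^3$ is
\be\label{mult}
\Pi R_j(A+v+v')^2\Pi=\rho_j^\mu(v+v')^2+\mathcal O(e_j).
\ee
So it has at most $C\cV_j$ singular values greater than $\frac14$. Each eigenvalue of $H_A$ in $[-2^{-j},2^{-j}]$ gives a singular value of $R_j(A)^2$ which is at least $\frac12$. By Weyl's inequality and (\ref{var}), the expected number of such eigenvalues is at most
\[
C\cV_j+16\,\E\|R_j^2-\E R_j^2\|_{HS}^2\le C\cV_j .
\]
By (P1) and translation invariance this gives $\E\tr P_j(H)(x,x)\le C8^{-j}$, and hence $\E\tau_j(x)\le C$.

Apply the $L^p$ inequality in (\ref{gauss}) to $\tau_j(y)$, use (\ref{grad}) with $x=0$, and average over $y\in\sq(0,2^j)$. With (\ref{moments}) the result is
\[
\E|\tau_j(y)-\E\tau_j(y)|^p\le Ce_j^p\,\E N_j(0)^2\le1 .
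\]
Thus $\E\tau_j(y)^p\le C$ for $j\le k$, and $\E N_k(x)\le C$ with a constant independent of $\La$. We choose $\La$ larger than this constant, which closes the induction. Part 1 now follows as in (\ref{tail}), and part 2 is step C with $k=K$. Part 3 follows from (\ref{mult}), the second bound in (\ref{var}), and translation invariance.

\subsection{control of the flow}

From now on $\La$ is fixed. Lemmas \ref{deriv} and \ref{photon}, together with $\sum_{j\le k}e_j^2\le Ce_k^2$, give for all fields
\be\label{hess}
0\le U_k\le C\cV_k,\qquad\|\nabla(W_k-W_{k-1})\|\le Ce_k\cV_k^{1/2},\qquad\|\nabla^2W_k\|\le Ce_k^2 .
\ee
We take $\eta$ so small that the Hessians of $W_k$ and $V_k$ have norm at most $\frac1{10}$ for $k\le K$.

For an adapted drift $u$ write $\tn u^2=\E\int_0^1\|u_t\|^2dt$ and $\xi(u)=B_1+\int_0^1u_tdt$. For a function $V$ put
\[
F_V(u)=\E V(\xi(u))+\tfrac12\tn u^2,\qquad(\Phi_Vu)_t=-\E[\nabla V(\xi(u))\,|\,\mathcal F_t].
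\]
If $\|\nabla^2V\|\le\frac1{10}$, then $\Phi_V$ has Lipschitz constant $\frac1{10}$, and Taylor's formula gives
\be\label{taylor}
\tfrac9{20}\tn y^2\le F_V(u+y)-F_V(u)-\langle u-\Phi_Vu,y\rangle\le\tfrac{11}{20}\tn y^2 .
\ee
In particular $F_V(u)-\inf F_V\le\tn{u-\Phi_Vu}^2$.

\begin{lem}\label{flowlem}
Let $k\le K$, and let $\nu$ be the probability measure proportional to $\exp(-W_K)\,d\gamma$.
\begin{enumerate}
\item The field $\xi^k$ is admissible, and $\|u_t^k(B)-u_t^k(B')\|\le\frac15\sup_{t'}\|B_{t'}-B'_{t'}\|$. The drift $u^k_t$ is orthogonal to constants, and $u^k_t(x)$ depends on $B$ only in $\sq(x,400\cdot2^k)$. The number $\cE_k$ is independent of $n$.
\item $\tn{u^k-\Phi_{V_k}u^k}\le Ce_k\cV_k^{1/2}$.
\item The relative entropy of the law of $\xi^K$ with respect to $\nu$ is at most $Ce_K^2\cV_K$, and
\be\label{trunc}
\Big|\log\int\exp(-W_K)\,d\gamma+\cE_Kn^3\Big|\le Ce_K^2\cV_K .
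\ee
\end{enumerate}
\end{lem}

\pr We define the conditional expectation in (\ref{flow}) for every path, by continuing $B$ after time $t$ with an independent Brownian motion and averaging. The Lipschitz bounds then follow by induction, and so does covariance under translations and reflections. The gradient $\nabla V_k$ is orthogonal to constants, so $u^k_t$ is too, and translation invariance gives $\E u_t^k=0$. The component of $\nabla V_k$ at $x$ depends on $\xi$ only in $\sq(x,200\cdot2^k)$, which gives the stated range. So $\cE_k$ is the expectation of a function of $B$ in $\sq(0,500\cdot2^k)$, and this function is the same for all $n\ge2000\cdot2^k$.

For part 2 let $\xi$ be admissible, and let $T,\theta$ be convolutions with $\|\theta\|\le1$. The field $\nabla W_j(\theta\xi)$ has mean zero, for the reason just given. The Poincar\'e inequality applied to each component gives
\be\label{HS}
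\E\|T\xi\|^2\le C\|T\|_{HS}^2,\qquad\E\|T\nabla W_j(\theta\xi)\|^2\le Ce_j^4\|T\|_{HS}^2 .
\ee
Now write
\begin{align*}
\nabla V_k(\xi)-\nabla V_{k-1}(\xi)={}&\theta_k\nabla(W_k-W_{k-1})(\theta_k\xi)+(\theta_k-\theta_{k-1})\nabla W_{k-1}(\theta_k\xi)\\
&+\theta_{k-1}\big(\nabla W_{k-1}(\theta_k\xi)-\nabla W_{k-1}(\theta_{k-1}\xi)\big).
\end{align*}
By (\ref{theta}), $\|\theta_k-\theta_{k-1}\|_{HS}^2\le C\cV_k$. So by (\ref{hess}) and (\ref{HS}) each of the three terms has $L^2(\PP)$ norm at most $Ce_k\cV_k^{1/2}$. Let $\delta_k$ be the quantity in part 2. Then $\delta_0=0$, and since $u^k=\Phi_{V_k}u^{k-1}$,
\[
\delta_k\le\tfrac1{10}\tn{u^{k-1}-u^k}\le\tfrac1{10}\big(\delta_{k-1}+Ce_k\cV_k^{1/2}\big).
\]
Since $\cV_{k-1}=8\cV_k$ and $\sqrt8<10$, part 2 follows.

For part 3, the same argument with $1-\theta_K$ in place of $\theta_k-\theta_{k-1}$ bounds $\nabla W_K(\xi^K)-\nabla V_K(\xi^K)$. Hence
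\[
F_{W_K}(u^K)-\inf F_{W_K}\le\tn{u^K-\Phi_{W_K}u^K}^2\le Ce_K^2\cV_K .
\]
By (\ref{BD}) and (\ref{entropy}) the left side dominates the relative entropy. Finally put $T=(1-\theta_K)^{1/2}$. By (\ref{HS}),
\[
|F_{W_K}(u^K)-\cE_Kn^3|\le\int_0^1\E\big|\big\langle T\nabla W_K\big((\theta_K+tT^2)\xi^K\big),T\xi^K\big\rangle\big|\,dt\le Ce_K^2\cV_K .
\]
With (\ref{BD}) this gives (\ref{trunc}).
\bigskip

By (\ref{det}) and (\ref{U}) we have $\hat Z_n\le\int\exp(-W_K)\,d\gamma$. Thus (\ref{trunc}) proves the upper bound in (\ref{main}).

\subsection{the small field event}

For the lower bound we write $r=2^K$ and $\cV=\cV_K$. Let $A=e_0G_K\xi^K$, and let $\mu$ be its effective mass from lemma \ref{local}. Removing the spatial average $\bar A$ from $A$ gives $A'=e_0\om^{-s}\theta_K\xi^K$.

\begin{lem}\label{good}
Let $0<\sigma\le1$ and let $e_K$ be sufficiently small depending on $\sigma$. Let $\cG$ be the event that
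\begin{enumerate}
\item in the field $A'$ we have $N_k(x)\le\La_*$ for all $k\le K$ and all $x$,
\item $\|A'\|_\infty\le\sigma$,
\item $\|R_K(A'+\vt)-R_K^\mu(\vt)\|\le\sigma$.
\end{enumerate}
Then $\PP(\cG)\ge\exp(-\sigma\cV)$.
\end{lem}

\pr By the Stone--Weierstrass theorem, $(1+it)^{-1}$ is a uniform limit on $\R$ of polynomials in $(1\pm it)^{-2}$. So there is a $\sigma'>0$ such that two of our resolvents are within $\sigma/2$ of each other whenever their squares are within $\sigma'$. With $\pi_M$ from (\ref{piM}), the polynomial $f_M=(1-\pi_M)^2(1+ir\la)^{-2}$ has degree less than $160Mr$. On $[-8,8]$ it differs from $(1+ir\la)^{-2}$ by at most $3\exp(-cM)$.

Divide $\mathbb T$ into at most $\cV$ boxes with sides between $r$ and $2r$. Call a box $\sq$ bad if, for some $x\in\sq$ and $k\le K$, we have $N_k(x)>\La_*$ or $|A(x)|>\sigma/2$, or if
\[
\big\|1_\sq\big(f_M(H_{A+\vt})-f_M(H_\vt^\mu)\big)\big\|>7\exp(-cM).
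\]
If no box is bad, then by the finite range of $f_M(H)$ the squares of the two resolvents differ by at most $CM^{3/2}\exp(-cM)$. We fix $M$ so that this is less than $\sigma'$.

For $x'\in\sq(x,2^k)$ the number $N_k(x')$ is at most the sum of $N_k(x+2^ky)$ over $y\in\{-1,0,1\}^3$. So by lemma \ref{local} and (\ref{gauss}) a given box is bad with probability at most
\[
C\sum_{k\le K}8^{K-k}\exp(-c/e_k^2)+C8^K\exp(-c\sigma^2/e_0^2)+C(M)e_K^2 .
\]
This tends to zero with $e_K$, uniformly in $K$. Whether a box is bad depends on $B$ only within distance $CMr$ of it. By the local lemma, there is no bad box with probability at least $\exp(-\sigma\cV/2)$.

It remains to pass from $A$ to $A'$. This does not affect the first condition, and it changes the other two quantities by at most $Cr|\bar A|$. Since the drift is orthogonal to constants, $\bar A$ is Gaussian. By lemma \ref{photon} the variance of $r\bar A$ is at most $Ce_0^2r^{2s+2}n^{-3}=Ce_K^2/\cV$. Therefore $\PP(Cr|\bar A|>\sigma/2)\le6\exp(-c\sigma^2\cV/e_K^2)$. Subtracting this from the previous bound proves the lemma.

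\subsection{small eigenvalues}\label{smallsec}

Choose $\zeta\in\frac{2\pi}n\Z$ with $1/r\le\zeta\le2/r$ and define the helical field
\be\label{helix}
a(x)=\zeta\,(\cos\zeta x_3,\ \sin\zeta x_3,\ 0).
\ee
We show in appendix \ref{B} that for $K\ge K_0$ there is a complex number $z_0$ with
\be\label{gap}
|z_0|\le\tfrac12,\qquad\|(H^\mu_{\vt+z_0a})^{-1}\|\le Cr .
\ee

\begin{lem}\label{small}
Let $\sigma$ be a sufficiently small constant. On the event $\cG$,
\[
\frac1{2e_K}\int_{-e_K}^{e_K}\Tr g_K(H_{A'+\vt+za})\,dz\le C|\log e_K|\,\cV .
\]
\end{lem}

\pr Let $X(z)=rH_{A'+\vt+za}$ and $R=(1+iX(0))^{-1}$. By (\ref{schwarz}) and the first condition of $\cG$, the Schatten norm of $R$ satisfies
\be\label{four}
\|R\|_4^4\le Cr^{-3}\sum_x\tau_K(x)\le C\cV .
\ee
For $|z|\le2$ we have $\|X(z)-X(0)\|\le C$. So for a large constant $L$ the four operators $X(z)\pm L\exp(\pm i\pi/4)$ are invertible, and the Schatten $4$-norms of their inverses are at most $C\|R\|_4$. Hence
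\[
\phi(z)=\det\frac{X(z)^4}{X(z)^4+L^4}=\det\Big(1-\frac{L^4}{X(z)^4+L^4}\Big)
\]
is analytic in this disc, and $|\phi|\le\exp(C\cV)$ there.

At $z_0$ we write
\[
iRX(z_0)=1+R\big(i(X(z_0)-X(0))-1\big).
\]
By the second and third conditions of $\cG$, the right side differs by at most $C\sigma$ from the same expression formed with $A'=0$ and mass $\mu$. The latter has inverse of norm at most $C$, by (\ref{gap}) and the bound on $X(z_0)-X(0)$. For small $\sigma$ we conclude that $\|X(z_0)^{-1}\|_4\le C\|R\|_4$. Thus
\[
|\phi(z_0)|^{-1}=|\det(1+L^4X(z_0)^{-4})|\le\exp(C\cV).
\]
For real $z$, (\ref{gbound}) gives $\Tr g_K(H_{A'+\vt+za})\le-C\log\phi(z)$. Lemma \ref{analytic} in appendix \ref{C} now gives the result.

\subsection{the lower bound}

Write $\hat Z_n=\int\Psi(\xi)\,d\gamma(\xi)$ as in (\ref{Z}). The function $\Psi\ge0$ does not depend on the constant modes. On the other modes $0<\theta_K\le1$, so the density of $\theta_K\xi$ is at most $(\det\theta_K)^{-1}$ times that of $\xi$. By (\ref{theta}) and (P2), this determinant is at least $\exp(-C\cV)$. Therefore
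\be\label{jac}
\hat Z_n\ge\exp(-C\cV)\int\Psi(\theta_K\xi)\,d\gamma(\xi).
\ee
The field $a$ is an eigenvector of $G_K$ with eigenvalue at least $cr^s$. So $a=e_0\om^{-s}\theta_K\xi_a$ with $\|\xi_a\|^2\le Ce_K^{-2}\cV$.

Let $\mathbb Q=\PP(\,\cdot\,|\,\cG)$. By F\"ollmer's theorem and lemma \ref{good}, under $\mathbb Q$ we have $B_t=\tilde B_t+\int_0^tu'$ with $\tilde B$ a Brownian motion and $\tn{u'}^2\le2\cV$. For real $z$ with $|z|\le e_K$,
\[
\xi^K(B)+z\xi_a=\tilde B_1+\int_0^1\big(u^K_t(\tilde B)+y_t\big)dt,\qquad y=u'+u^K(B)-u^K(\tilde B)+z\xi_a .
\]
The Lipschitz bound on $u^K$ gives $\tn y^2\le C\cV$. Inequality (\ref{taylor}) is valid for any filtration in which $\tilde B$ is a Brownian motion. So lemma \ref{flowlem} gives, with expectations under $\mathbb Q$,
\[
F_{V_K}\big(u^K(\tilde B)+y\big)\le\cE_Kn^3+C\cV .
\]
By (\ref{Nlip}), all the cutoff factors $\chi$ equal $1$ at the field $A'+za$, $\mathbb Q$-almost surely. So (\ref{U}) is an equality there. Jensen's inequality and the entropy bound (\ref{entropy}) now give
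\[
\log\int\Psi(\theta_K\xi)\,d\gamma\ge-\cE_Kn^3-C\cV-N_f\,\E_{\mathbb Q}\Tr g_K(H_{A'+\vt+za}).
\]
Average over $z$ and use lemma \ref{small} and (\ref{jac}). This is the lower bound in (\ref{main}).

Suppose finally that $\varphi\ne0$ and $n\le4000r$. Then (\ref{gap}) holds with $z_0=0$ and a constant $C(\varphi)$. For $\sigma$ small depending on $\varphi$, the proof of lemma \ref{small} gives $\Tr g_K(H_{A'+\vt})\le C(\varphi)$ on $\cG$, and we take $z=0$ above. This requires $e_K$ to be small depending on $\varphi$; if it is not, then $|\log e_K|\le C(\varphi)$ in any case. Proposition \ref{prop} is proved.

\subsection{the choice of the last scale}

Let $K_1$ be the largest $k$ with $e_k\le\eta$, and define $\cE=\cE_{K_1}-4N_f\log20$. Given $n$, let $K\le K_1$ be the largest index with $2000\cdot2^K\le n$. The hypotheses $e_0\le c$ and $n\ge C$ ensure $K\ge K_0$.

On a torus large enough for scale $K_1$ we have $0\le W_{K_1}-W_K\le C\cV_K$ by (\ref{hess}). Applying (\ref{trunc}) there at both scales gives $|\cE_{K_1}-\cE_K|\le C8^{-K}$. So we can replace $\cE_K$ by $\cE_{K_1}$ in proposition \ref{prop}.

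If $K=K_1$, then $e_K\ge c$ and $\cV_K=(g/e_K)^{6/(2s-1)}\le Cg^{6/(2s-1)}$. If $K<K_1$, then $n\le4000\cdot2^K$ and $e_K\ge cg$. In either case proposition \ref{prop} gives theorem \ref{thm1}.

\section{The stability bound}

In this section $K$ is the largest integer such that $r=2^K$ satisfies
\be\label{K}
2000\,r\ep\le1,\qquad r|\bar m_0|\le\tfrac12,\qquad e_K\le\eta .
\ee
It does not depend on $\ell$. The hypothesis on $\ep$ in theorem \ref{thm2} ensures $K\ge K_0$. We have
\be\label{sizes}
\cV=\cV_K\le C(\bar m)\big(1+e^{6/(2s-1)}\big)\ell^3,\qquad c(\bar m)\min(1,e)\le e_K\le e .
\ee

\subsection{the mass counterterm}

\begin{lem}\label{tune}
One can choose $m\in[-1,1]$, independent of $n$, so that on every torus with $n\ge2000r$ the effective mass $\mu$ of $A=e_0G_K\xi^K$ satisfies $r|\mu-\bar m_0|=o(1)$. Here $o(1)$ tends to zero with $e_K$, uniformly in $K$ and $n$.
\end{lem}

\pr First take $n=2000r$. The flow depends continuously on $m$, so the pairs $(m,\mu)$ which satisfy (\ref{mass}) form a compact set. Let $I_\pm$ be the set of $m\in[-1,1]$ which admit such a $\mu$ with $\pm(\mu-\bar m_0)\ge0$. These sets are closed, they cover $[-1,1]$, and $\pm1\in I_\pm$. So they have a common point, which we take as $m$.

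For this $m$ there are $\mu_-\le\bar m_0\le\mu_+$ which both satisfy (\ref{mass}). Let $j\le K$ be the largest index with $2^j\max|\mu_\pm|\le2$. Comparing $\rho_j^{\mu_+}(0)$ with $\rho_j^{\mu_-}(0)$ gives $2^j(\mu_+-\mu_-)\le Ce_j$. Thus $2^j|\mu_\pm|\le\frac12+Ce_j\le1$, which forces $j=K$. Hence $r|\mu_+-\bar m_0|\le Ce_K$.

To pass to other tori, let $f(\la)=(1+ir\la)P_K(\la)$. By finite range, the matrix $\Pi f(H_A)\Pi$ is the same for all $n\ge2000r$. By (P1) the functions $t\mapsto f(t/r)$ on $|t|\le8r$ are uniformly Lipschitz and decay uniformly. So they extend to a precompact family in $C_0(\R)$. Approximating them by polynomials in $(1\pm it)^{-1}$ and using (\ref{mass}), we find on every torus
\[
\Pi f(H_A)\Pi=f(\mu\beta)+o(1)=P_K(\mu)(1+ir\mu\beta)+o(1).
\]
Since $P_K(\mu_+)\ge c$, comparison with $n=2000r$ gives $r\mu=r\mu_++o(1)$.

\subsection{proof of theorem 2}

By (\ref{det}) the free partition function is $\hat Z_n(0,\bar m_0)=\exp(-\cE^0n^3-I_0)$, where
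\[
\cE^0=N_f\sum_{k=1}^K\tr w_k(H_0^{\bar m_0})(0,0),\qquad I_0=N_f\Tr g_K(H^{\bar m_0}_\vt).
\]
Here $\cE^0$ is independent of $n$ and $\varphi$. Since $\ell\ge1$, the free eigenvalues at the momentum $(\varphi+2\pi j)/n\in[-\pi,\pi]^3$ satisfy
\be\label{freegap}
|\la|\ge c(\bar m,\varphi)\,(1+|j|)/n .
\ee
With (\ref{gbound}) this gives $0\le I_0\le C(\bar m,\varphi)\cV$. We take $m$ from lemma \ref{tune} and define
\[
m_0=m-\bar m_0,\qquad\varepsilon_0=\cE_K(e_0,m)-\cE^0 .
\]
Part 1 follows from proposition \ref{prop} and (\ref{sizes}).

For part 2 let $e\to0$ with $\ell$ bounded. Then $e_K\to0$ and $\cV$ is bounded. Write $\Psi=\exp(-W_K-I)$, so that $0\le I\le\infty$. By (\ref{trunc}),
\be\label{ratio}
\frac{\mathsf Z(\ep,\ell,e)}{\mathsf Z(\ep,\ell,0)}=(1+o(1))\int\exp(I_0-I)\,d\nu .
\ee
The integrand is bounded. By lemma \ref{flowlem} and Pinsker's inequality, the total variation distance between $\nu$ and the law of $\xi^K$ tends to zero. So it is enough to show that $I(\xi^K)-I_0\to0$ in probability.

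The gauge field at $\xi^K$ is $A'+A''+\vt$, where $A''=e_0\om^{-s}(1-\theta_K)\xi^K$. Summing the Fourier series of $A''$ gives
\[
r\,\E\|A''\|_\infty\le Cre_0n^{-3/2}\Tr\big(\om^{-s}P_K(\om)\big)\le Ce_K\cV^{1/2}\to0 .
\]
We combine this with lemma \ref{good} for arbitrarily small $\sigma$, with (\ref{Nlip}), and with lemma \ref{tune}. With probability tending to one, all cutoff factors equal $1$, the bound (\ref{four}) holds, and the resolvent $R$ in this gauge field satisfies $\|R-R_K^{\bar m_0}(\vt)\|=o(1)$.

On this event $I=N_f\sum_ig_K(\la_i)$, where we order the eigenvalues by increasing modulus. By (\ref{four}), $(1+r^2\la_i^2)^{-2}\le C\cV/i$. So by (P1) the tail of the sum is uniformly small, and the same is true for $I_0$. For each fixed $i$, Weyl's inequality shows that $r|\la_i|$ approaches its free value, which is bounded away from zero by (\ref{freegap}). Away from zero the functions $t\mapsto g_K(t/r)$ are uniformly Lipschitz. Hence $I-I_0\to0$, uniformly in $\ep$, and theorem \ref{thm2} is proved.

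\subsection{the field strength}

Extensive bounds have a consequence which does not mention the vacuum energy. Let $\langle\cdot\rangle$ be the normalized expectation defined by (\ref{Z}). Let $\mathcal A=\ep^{s-3/2}\om^{-s}\xi$ be the gauge field on the original lattice, extended periodically.

\begin{cor}
Fix $e>0$. There is a Schwartz seminorm $|\cdot|_*$ such that for every test two-form $J$
\[
\big\langle(d\mathcal A,J)^2\big\rangle\le C(e)\,|J|_*^2,
\]
uniformly in small $\ep$, in $\ell\ge1$, in $|m|\le1$ and in $\varphi$. In particular the laws of $d\mathcal A$ are tight in $\mathcal S'(\R^3)$ as $\ep\to0$ and $\ell\to\infty$.
\end{cor}

\pr Take $K$ as in (\ref{K}) with $\bar m=0$. By (\ref{main}) and (\ref{trunc}), the interacting measure has density at most $\exp(C(e)\ell^3)$ with respect to $\nu$. The measure $\nu$ has mean zero and its potential has Hessian at least $\frac9{10}$. So for a linear map $T$,
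\[
\nu\big(\|T\xi\|>2\|T\|_{HS}+t\|T\|\big)\le\exp(-t^2/4).
\]
Integrating in $t$ gives $\langle\|T\xi\|^2\rangle\le C\|T\|_{HS}^2+C(e)\ell^3\|T\|^2$.

Let the components of $T\xi$ be the $n^3$ lattice translates of $(d\mathcal A,J)$. Put $f=(-\Delta)^{-s/2}d^*J$ on the original torus, with $J$ periodized. Then $\|T\|_{HS}^2=n^3\|f\|^2_{L^2}$ and $\ell^3\|T\|^2=n^3\sup|\hat f|^2$. Since $|\hat f(v)|\le C|v|^{1-s}|\hat J(v)|$, both are at most $n^3|J|_*^2$ for a suitable seminorm. Dividing by $n^3$ and using translation invariance gives the claim.
\bigskip

\rems
\begin{enumerate}
\item Theorem \ref{thm1} applies whatever the mass counterterm, as long as $|m|\le1$. Hence any counterterms which give stability on the unit torus give extensive bounds on all larger tori, for small $\ep$. This applies in particular to the counterterms of \cite{Dim22}.
\item Theorem \ref{thm1} is uniform in $\varphi$. So it remains true if the constant modes of the gauge field are integrated over instead of being suppressed.
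\item We do not reach the just renormalizable endpoint $s=\frac12$. There $e_k$ no longer decays in the ultraviolet, and the probability of a bad box is not controlled. We also do not prove that the continuum limit is unique, or that our counterterms can be replaced by finite orders of perturbation theory.
\end{enumerate}

\appendix

\section{probabilistic results}\label{A}

\begin{enumerate}
\item \emph{Gaussian inequalities} \cite{Pis}. An admissible $\xi$ has Lipschitz constant $2$ in the Cameron--Martin directions. So for Lipschitz $F$, $l\ge2$ and $t>0$,
\be\label{gauss}
\begin{split}
\|F(\xi)-\E F(\xi)\|_{L^l}&\le C(l)\,\|\nabla F(\xi)\|_{L^l},\\
\PP\big(F(\xi)>\E F(\xi)+t\big)&\le\exp\big(-t^2/(8\,\mathrm{Lip}(F)^2)\big),
\end{split}
\ee
with $F$ continuously differentiable in the first line. For a measure whose potential has Hessian at least $c_0>0$, a $1$-Lipschitz function has variance at most $1/c_0$, and exceeds its mean by $t$ with probability at most $\exp(-c_0t^2/2)$ \cite{Led}.

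\item \emph{The variational formula} \cite{BD,Leh}. For bounded measurable $V$,
\be\label{BD}
-\log\int\exp(-V)\,d\gamma=\inf_uF_V(u).
\ee
For a Brownian motion and an adapted drift $u$ on any filtered probability space,
\be\label{entropy}
\mathrm{Ent}\big(\text{law of }\xi(u)\,\big|\,\gamma\big)\le\tfrac12\tn u^2 .
\ee

\item \emph{F\"ollmer's theorem} \cite[Theorem 2]{Leh}. Let $\mathbb Q$ be absolutely continuous with respect to Wiener measure $\PP$. There is an adapted $u'$ such that $B_t-\int_0^tu'$ is a Brownian motion under $\mathbb Q$, and $\frac12\E_{\mathbb Q}\int_0^1\|u'_t\|^2dt=\mathrm{Ent}(\mathbb Q|\PP)$.

\item \emph{The Lov\'asz local lemma} \cite[Lemma 5.1.1]{AS}. Let $0<t<1$. Suppose that each of $l$ events has probability at most $t(1-t)^D$, and is independent of the family of all the others except at most $D$ of them. Then none of them occurs with probability at least $(1-t)^l$.
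\end{enumerate}

\section{a gap in a complex field}\label{B}

\begin{lem}
Let $a$ be the field (\ref{helix}) with $\zeta$ sufficiently small, and let $|\mu|\le\frac32$. There is a $z_0$ with $|z_0|\le\frac12$ and $\|(H^\mu_{\vt+z_0a})^{-1}\|\le C/\zeta$.
\end{lem}

\pr We use the momentum $v\in\vt+\frac{2\pi}n\Z^3$, reduced to $[-\pi,\pi]^3$, and write $h=h^0(v)$. Since $a$ commutes with shifts in the first two directions, expanding (\ref{symbol}) gives, for $|z|\le1$,
\be\label{expand}
\zeta^{-1}H^\mu_{\vt+za}=\zeta^{-1}h+zQ+\mathcal O(\zeta+|\mu|/\zeta),\qquad Q=\cos(\zeta x_3)\,\partial_1h+\sin(\zeta x_3)\,\partial_2h .
\ee
Let $E$ be the projection on $|v|\le\zeta/3$. The operator $Q$ changes $v_3$ by $\pm\zeta$, so $EQE=0$. On the range of $1-E$ the operator $\zeta^{-1}h$ has a bounded inverse. For small $z$ it is therefore enough to invert the Schur complement of $\zeta^{-1}h+zQ$ on the range of $E$. It equals
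\be\label{schur}
\zeta^{-1}h-z^2EQ\,\zeta h^{-1}QE+\mathcal O(|z|^3).
\ee
Put $P=v/\zeta$ and $\alpha_\pm=\frac12(\alpha_1\pm i\alpha_2)$. For $|v|\le2\zeta$ we have $\zeta^{-1}h=\alpha\cdot P+\mathcal O(\zeta)$ and $\partial_jh=\alpha_j+\mathcal O(\zeta)$. Only terms with no net change of momentum survive in (\ref{schur}). So, up to $\mathcal O(\zeta)$, the operator $EQ\zeta h^{-1}QE$ is the multiplier
\[
\alpha_+\big(\alpha\cdot P+\alpha_3\big)^{-1}\alpha_-+\alpha_-\big(\alpha\cdot P-\alpha_3\big)^{-1}\alpha_+=\Xi+\mathcal O(|P|),\qquad\Xi=i\alpha_1\alpha_2\alpha_3 .
\]
The matrix $\Xi$ is Hermitian, has square one, and commutes with each $\alpha_j$. For $z=t\exp(i\pi/4)$ with $t>0$, the expression (\ref{schur}) becomes
\[
X+\mathcal O(t^2|P|)+\mathcal O(t^3+\zeta),\qquad X=\alpha\cdot P-it^2\Xi,\qquad X^*X=|P|^2+t^4 .
\]
The error times $X^{-1}$ has norm $\mathcal O(t+\zeta/t^2)$. Fix $t$ small and then take $\zeta$ small. Then $\zeta^{-1}h+zQ$ has inverse bounded by $Ct^{-2}$. By (\ref{expand}) this proves the lemma when $|\mu|\le ct^2\zeta$. For larger $|\mu|$ we take $z_0=0$.

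\section{a bound for analytic functions}\label{C}

The following is a standard estimate of Cartan type.

\begin{lem}\label{analytic}
Let $\phi$ be analytic near the closed unit disc, with $\log|\phi|\le b$ in the disc. Suppose that $\log|\phi(z_0)|\ge-b$ for some $|z_0|\le\frac12$. Then for $0<t\le\frac12$
\[
\frac1{2t}\int_{-t}^t\log|\phi(z)|\,dz\ge-Cb\,|\log t| .
\]
\end{lem}

\pr In the disc, $b-\log|\phi|$ is the sum of a nonnegative harmonic function and of the Green's functions $\log|(1-\bar z_iz)/(z-z_i)|$ of the zeros $z_i$. It suffices to show that the average of each summand over $[-t,t]$ is at most $C|\log t|$ times its value at $z_0$. For the harmonic part, and for zeros with $|z_i|\ge\frac34$, this is Harnack's inequality. For a zero with $|z_i|<\frac34$, the average is at most $C|\log t|$ and the value at $z_0$ is at least $c$.

\end{document}
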